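# Borel actions of amenable Lie groups: hyperfiniteness, volume-preserving orbit equivalence, and Rudolph tilings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Borel action of an almost connected amenable locally compact group is essentially hyperfinite. The same proof answers Weiss's question for finitely generated amenable linear groups over global fields, including the lamplighter group. We then classify free Borel actions of simply connected solvable Lie groups of dimension at least two, up to orbit equivalences that are volume-preserving diffeomorphisms on every orbit. For $\mathbb R^d$ this is the Borel form of Rudolph's smooth orbit equivalence theorem. Finally, we prove Rudolph's rectangular tiling theorem on every orbit of a free Borel $\mathbb R^d$-flow, answering a question of Slutsky.

## 1. Introduction

All acting groups are locally compact and second countable, and they act on standard Borel spaces. A countable Borel equivalence relation is *hyperfinite* if it is an increasing union of finite Borel equivalence relations. An action is *essentially hyperfinite* if its orbit relation is Borel reducible to a hyperfinite relation. We call an action or relation *tame* if it has a Borel transversal, and reserve "smooth" for $C^\infty$.

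Each orbit of a free action carries a copy of a fixed right Haar measure. A *Lebesgue orbit equivalence* (LOE) is a Borel bijection that maps orbits onto orbits and preserves these measures. Slutsky [S1, Theorem 9.1] proved that free non-tame $\mathbb R^d$-flows are LOE if and only if they have the same number of ergodic invariant probability measures. His paper leads to three problems.

### Which groups can be treated?

The classification rests on hyperfiniteness, and Weiss's question whether Borel actions of countable amenable groups are hyperfinite is open.

Essential hyperfiniteness is known for compactly generated groups of polynomial growth [JKL] and for abelian groups [GJ, Co]. Among countable groups it is also known for locally nilpotent groups [SS], polycyclic groups [CJMST], and groups satisfying a slow intermediate growth bound [GMRS]. For *free* actions, [CJMST] also covers solvable groups of finite Prüfer rank and $\mathbb Z_2\wr\mathbb Z$. The non-free case for $\mathbb Z_2\wr\mathbb Z$ was left open there; see the discussion in [GMRS, §1].

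**Theorem A.** *Every Borel action, free or not, of each of the following groups is essentially hyperfinite:*

1. *an almost connected amenable group, in particular a connected solvable Lie group;*
2. *a finitely generated amenable subgroup of $\mathrm{GL}_n(\mathbb K)$, where $\mathbb K$ is a global field.*

Part (2) includes $\mathbb Z_2\wr\mathbb Z\le \mathrm{GL}_2(\mathbb F_2(t))$. We do not settle Weiss's question in general, or for $\mathbb Z\wr\mathbb Z$.

### Can one map preserve both volume and smooth structure?

Rudolph [R1] proved this for ergodic measure-preserving $\mathbb R^d$-flows, $d\ge2$, after discarding null sets. In the Borel setting, [S1] gives measure-preserving maps that are discontinuous on orbits, and [S4] gives diffeomorphisms that need not preserve volume. We obtain both properties at once, and allow different acting groups.

For a free action on $X$, let $e(X)$ be the cardinality of the set of ergodic invariant probability measures of the orbit relation on a cocompact cross section. For unimodular groups, this is the number of ergodic invariant probability measures of the action [S1, Proposition 4.4].

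**Theorem B.** *Let $G\curvearrowright X$ and $G'\curvearrowright Y$ be free non-tame Borel actions of almost connected amenable groups.*

1. *The actions are LOE if and only if $e(X)=e(Y)$.*
2. *Suppose that $G,G'$ are simply connected solvable Lie groups of the same dimension $d\ge2$, and that $e(X)=e(Y)$. Then there is an LOE that is a $C^\infty$ diffeomorphism on every orbit.*

Part (2) is new already for $G=G'=\mathbb R^d$. It fails for $d=1$, where such a map is an isometry on each orbit.

### Do regular tilings exist on every orbit?

Rudolph [R2] tiled almost every orbit of a free measure-preserving $\mathbb R^d$-flow using $2^d$ boxes. Kra, Quas and Şahin [KQS] reduced the number to $d+1$, which they showed is optimal for $d=2$. Slutsky [S1, Theorem 7.1] obtained Rudolph's tiling off a set that is null for all invariant probability measures, and asked whether that set can be removed. He settled the case $d=1$ in [S2].

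**Theorem C.** *Let $(T_i)$ be either of the following families of boxes in $\mathbb R^d$:*

1. *the $2^d$ half-open boxes with sides in $\{1,\alpha\}$, where $\alpha>0$ is irrational;*
2. *$T_0=[0,\alpha)^d$ and $T_i=[0,1)^{i-1}\times[\alpha,1)\times[0,\alpha)^{d-i}$ for $1\le i\le d$, where $0<\alpha<1$ and $1,\alpha,\dots,\alpha^d$ are linearly independent over $\mathbb Q$.*

*For every free Borel flow $\mathbb R^d\curvearrowright X$ there are Borel sets $C_i$ such that the tiles $c+T_i$, $c\in C_i$, partition $X$. Moreover, there are Borel bijections between the sets $C_i$ that keep each point in its orbit.*

The proof of Theorem C, in §8, is independent of §§3–7.

## 2. Conventions and quoted results

Fix compact symmetric identity neighborhoods $F_1\subset F_2\subset\cdots$ of $G$ that absorb all compact sets. A Borel action is continuous for some compatible Polish topology [BK], so the relation $y\in Ax$ is Borel for compact $A$. Choices from countable sets are made Borel by the Lusin–Novikov theorem.

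A (cocompact) *cross section* is a Borel set $C\subset X$ for which there are compact symmetric identity neighborhoods $U\subset V$ such that the sets $Uc$, $c\in C$, are disjoint and $VC=X$. One exists for every $U$, with $V=U^2$, whether or not the action is free (Kechris and Conley; see [S1, §2]). A set $Ugx$ contains at most one point of $C$. Thus $|C\cap Ax|$ is bounded uniformly in $x$ for compact $A$.

We use the following standard results.

**(F1)** A Borel graph with degrees less than $M$ has a Borel proper $M$-coloring and a Borel maximal independent set [KST].

**(F2)** A countable Borel equivalence relation is hyperfinite if it reduces to a hyperfinite relation, or has a hyperfinite subrelation of finite index. Hyperfinite relations are generated by Borel automorphisms [JKL, §1].

**(F3)** Let $E$ be an aperiodic countable Borel equivalence relation on $C$. The following are in [DJK].

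- If $E$ is non-tame, then $E_0$ embeds in $E$, and some invariant Borel restriction of $E$ is non-tame and has no invariant probability measure.
- If $E$ is hyperfinite and has no invariant probability measure, there is a Borel injection $C\times\mathbb N\to C$ sending $(c,n)$ into the class of $c$ (Nadkarni).
- If $E$ has an invariant probability measure, there is an invariant Borel assignment $c\mapsto\mu_c$ of ergodic invariant probability measures such that $\mu\{c:\mu_c=\mu\}=1$ for every ergodic invariant probability measure $\mu$.

**(F4)** If a continuous action of a Polish group on a Polish space has a Borel orbit relation, then an element carrying $x$ to $y$ can be chosen as a Borel function of the equivalent pair $(x,y)$ [BK, Theorem 7.1.2].

**(F5)** A Borel family of atomless standard probability spaces admits a Borel family of measure-preserving Borel bijections with $[0,1)$ [Ma].

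**(F6)** Two equally long lists of orientation-preserving smooth embeddings of the closed unit ball in $\mathbb R^d$, $d\ge2$, each list having disjoint images, differ by an orientation-preserving diffeomorphism (the disc theorem [Pa]). If two volume forms on a connected oriented manifold have a compactly supported difference of integral zero, they differ by a compactly supported diffeomorphism [Mo].

## 3. Hyperfiniteness

Give $\mathbb R^k$ the sup norm. Call $G$ *admissible* if it has

- a continuous homomorphism $\pi:G\to\mathbb R^k$ with closed image, and
- a symmetric subadditive function $\ell:N\to\mathbb N$ on $N=\ker\pi$, with $\ell(1)=0$,

such that the balls $B(R)=\{\ell\le R\}$ are compact, absorb the compact subsets of $N$, and satisfy:

**(D)** $B(2R)$ is covered by a bounded number of translates $B(R)n$, uniformly in $R\ge1$.

**(L)** For each compact $A\subset G$ there is $\lambda$ such that $aB(R)a^{-1}\subset B(\lambda R)$ for all $a\in A$ and $R\ge1$.

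Let an admissible group $G$ act on $X$, with cross section $C$. On each orbit define the Borel pseudometric
$$h(x,y)=\inf\{|\pi(g)|:gx=y\}.$$

To handle stabilizers, call $x$ *$j$-regular* if for each $s\in G_x$ there is
$$s'\in G_x\cap F_j^{\lceil j|\pi(s)|\rceil+j}\qquad\text{with}\quad |\pi(s)-\pi(s')|\le1 .$$
In a free action, every point is $1$-regular.

In general, each $x$ is $j$-regular for all large $j$. Indeed, choose in $\pi(G_x)$ a basis of its real span. Also choose a finite $1$-dense subset of the part of $\pi(G_x)$ lying in the parallelepiped of that basis. Lift these finitely many vectors to $G_x$. Every $v\in\pi(G_x)$ is then within $1$ of the image of a word of length $O(|v|+1)$ in the lifts.

Regularity is used only through the following consequence.

**(R)** *For each compact $Q$ and each $j$ there is a compact $Q'$ with this property. If $x$ is $j$-regular and $y,z\in Qx$, then some $g\in Q'$ satisfies $gy=z$ and $|\pi(g)|\le h(y,z)+2$.*

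To see this, write $y=ax$ and $z=a'x$ with $a,a'\in Q$. Choose $s\in G_x$ with $|\pi(a'sa^{-1})|\le h(y,z)+1$. Then $|\pi(s)|\le4\max_Q|\pi|+1$, and $g=a's'a^{-1}$ works.

**Proposition 3.1.** *There is an integer $m$ with the following property. For every compact $K\subset G$ and every $j$, there are a compact set $L$ and Borel maps $\varphi_1,\dots,\varphi_m:X\to C$ such that:*

- *$\varphi_i(x)\in Lx$ for all $x$ and $i$;*
- *for each $j$-regular $x$, some $\varphi_i$ is constant on $Kx$.*

As in [CJMST], we use sets that are far longer in the normal subgroup than in the quotient. Random radii, as in [BY], will put their boundaries in general position.

*Proof.* Let $R$ be a large integer, to be chosen last. Say that a set depending on $R$ has *size $R$* if it lies in $AB(\lambda R)$, with the compact set $A$ and the constant $\lambda$ independent of $R$. By (L), products and inverses of such sets have size $R$.

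**Step 1: a net.** Let $\lambda_0$ be given by (L) for $U$. Join distinct $c,c'\in C$ when $c'\in UB(R/\lambda_0)Uc$, and let $D$ be a Borel maximal independent set. With $A_0=VU^2$, we have
$$X=A_0B(R)D.\tag{1}$$
Each set $UB(R/2\lambda_0)y$ contains at most one point of $D$. By (L) and (D), a set of size $R$ is covered by boundedly many right translates of $UB(R/2\lambda_0)$. Hence
$$\sup_x|D\cap Qx|\text{ is bounded independently of }R\text{ whenever }Q\text{ has size }R.\tag{2}$$
Iterating (D) also gives a constant $\nu$, independent of $K$ and $j$, such that
$$\sup_x|C\cap A_0B(R)x|=O(R^\nu).\tag{3}$$
Fix an integer $p>\nu$.

**Step 2: constants independent of $R$.** Enlarge $K$ so that it is symmetric and contains $A_0$. Choose $r\ge\max(2,\max_K|\pi|)$. Since $\pi$ is open onto its image, there are compact sets $A_t$, $t>0$, with $\pi(A_t)\supset\{v\in\pi(G):|v|\le t\}$.

By (2) and (F1), there is a Borel coloring of $D$ with $M$ colors, $M$ independent of $R$, in which distinct $c,c'$ get different colors whenever
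$$c'\in B(2R)A_{7r}B(3R)c.$$
Put $H=6rM+3r$ and $A=A_0\cup A_{H+2}$. Apply (R) to $Q=A^{-1}K$ to get $Q'$. By compactness there is an integer $b$ such that
$$\{g\in Q':|\pi(g)|\le t\}\subset A_tB(b)\qquad\text{for }t=7r\text{ and }t=H+2.$$
None of these constants depends on $R$. Assume $R\ge b$.

For $c\in D$, put
$$u_c(y)=\min\{\ell(n):y\in Anc\},$$
with value $\infty$ if no such $n\in N$ exists. For $j$-regular $x$ and $y,y'\in Kx$, we claim:

(a) If $h(y',c)\le H$, then $u_c(y')\le u_c(y)+b$.

(b) If $c\ne c'$, $h(c,c')\le6r$ and $u_c(y),u_{c'}(y)\le2R$, then $c$ and $c'$ have different colors.

For (a), let $n$ attain $u_c(y)$. Both $nc$ and $y'$ lie in $Qx$, and $h(nc,y')=h(c,y')$. By (R), $y'\in AB(b)nc$.

For (b), let $n,n'$ attain the two minima. Applying (R) to $nc$ and $n'c'$ gives $n'c'\in A_{7r}B(b)nc$. Thus $c'\in B(2R)A_{7r}B(3R)c$.

**Step 3: general position.** For large $R$, there are Borel functions $\rho_1,\dots,\rho_p:D\to\{R+1,\dots,2R\}$ such that
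$$\text{for each }z\in C\text{ there is }i\text{ with }|u_c(z)-\rho_i(c)|>b\text{ for all }c\in D.\tag{4}$$

First regard the values $\rho_i(c)$ as independent and uniform. Treat each tuple $(\rho_i(c))_{i\le p}$ as one variable. For $c_0\in D$, consider the event that (4) fails at some $z\in C\cap A_0B(R)c_0$. Only points $c$ with $u_c(z)\le3R$ matter. By (2), each event involves at most $\Delta$ variables and each variable occurs in at most $\Delta$ events, with $\Delta$ independent of $R$. By (3), each event has probability at most
$$O(R^\nu)\bigl(\Delta(2b+1)/R\bigr)^p=O(R^{\nu-p}).$$

Using (F1), color the variables so that no event involves two of the same color. Fix their values one color at a time. By Markov's inequality, each variable has a value that multiplies the conditional probability of each of its events by at most $2\Delta$. Take the least such value. This procedure is Borel.

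At the end, each event has conditional probability at most $(2\Delta)^\Delta O(R^{\nu-p})$. For large $R$ this is less than $1$, so no event occurs. With (1), this proves (4).

**Step 4: a greedy rule.** Fix $i\le p$ and $y\in X$. Call $c\in D$ *active* if $u_c(y)\le\rho_i(c)$. Process the finitely many active points in increasing order of their colors from Step 2, breaking ties by a Borel linear order.

- Discard a point if an earlier retained point is within $h$-distance $r$.
- Otherwise retain it, and give it the least positive integer label not used by an earlier retained point within $h$-distance $6r$.

Retained points within $6r$ of $c$ have the form $gc$ with $|\pi(g)|\le7r$, and the corresponding vectors $\pi(g)$ are more than $r$ apart. So all labels are at most $14^k$.

Let $\varphi_{i,l}(y)$ be the retained point with label $l$ within $h$-distance $3r$ of $y$. There is at most one. If there is none, use the least point of $C\cap Vy$. These $m=p\cdot14^k$ maps are Borel, and $\varphi_{i,l}(y)\in(B(2R)A^{-1}\cup V)y$.

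Now let $x$ be $j$-regular. Choose $z\in C\cap Kx$, and choose $i$ as in (4). By (a), the active points $c$ with $h(x,c)\le H-r$ are the same for all $y\in Kx$. By (b), the outcome at an active point depends only on chains of active points with strictly decreasing colors and steps of length at most $6r$. Therefore the outcome at every $c$ with $h(x,c)\le2r$ is the same for all $y\in Kx$.

By (1), some point within $r$ of $x$ is active at $x$. So some point $c$ within $2r$ of $x$ is retained, say with label $l$. Then $\varphi_{i,l}(y)=c$ for all $y\in Kx$. ∎

**Corollary 3.2.** *Borel actions of admissible groups are essentially hyperfinite.*

*Proof.* Apply the proposition successively with $j=n$ and $K=L_{n-1}\cdots L_1F_n$, obtaining $L_n$ and maps $\varphi_{n,i}$. Put $\psi_{n,i}=\varphi_{n,i}\circ\cdots\circ\varphi_{1,i}$. The fibers of $\psi_{n,i}|C$ are finite and increase with $n$. They define a hyperfinite subrelation $E_i$ of the orbit relation on $C$.

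Given $x$, for all large $n$ some $\psi_{n,i}$ is constant on $F_nx$. One index $i$ works infinitely often, and then $C\cap Gx$ is a single $E_i$-class. Partition $C$ into invariant Borel sets according to the least $i$ with this last property. The orbit relation is hyperfinite on each part. ∎

*Proof of Theorem A.* The property that all Borel actions are essentially hyperfinite passes:

- to closed subgroups, by inducing the action;
- from $G/W$ to $G$ when $W$ is compact and normal, by passing to the standard Borel space $X/W$;
- from an open subgroup of finite index to the group, by (F2) applied on a cross section for the subgroup.

Also, (D) holds whenever $B(1)$ is a neighborhood of the identity in $N$ and the Haar measure of $B(R)$ is comparable to a power of $R$. To see this, take a maximal disjoint family of translates $B(R/2)n$ with $n\in B(2R)$.

(1) By the Gleason–Yamabe theorem and these reductions, assume that $G$ is a connected amenable Lie group. A Levi subgroup $S$ is then compact. If $N_0$ is the nilradical, then $N_0S$ is closed and contains $[G,G]$. Thus $G/N_0S\cong\mathbb R^k\times\mathbb T^l$. Let $\pi$ be the projection to $\mathbb R^k$.

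Its kernel $N$ contains $N_0$ cocompactly, so it is compactly generated of polynomial growth. Let $\ell$ be the word length for a compact symmetric generating neighborhood. Ball volumes are comparable to a power of the radius [Gu, Br], which gives (D). The conjugates of the generating neighborhood by a compact set lie in a single ball, which gives (L).

(2) By the Tits alternative and the Lie–Kolchin theorem, a subgroup of finite index is triangularizable over a finite extension of $\mathbb K$. Its entries lie in a ring of $S$-integers. It is therefore discrete in a finite product of upper triangular groups over local fields. Admissibility passes to finite products, so consider one such factor.

Let $\pi(g)=(\log|g_{ii}|)_i$. This has closed image. On its kernel put
$$\ell_0(g)=\min\{t\ge0:|g_{ij}|\le t^{j-i}/(j-i)!\text{ for all }i<j\}.$$
The binomial theorem shows that $\ell_0$ is subadditive. The formula for the inverse of a triangular matrix gives $\ell_0(g^{-1})=O(\ell_0(g))$. Set $\ell(g)=\lceil\max(\ell_0(g),\ell_0(g^{-1}))\rceil$.

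Haar measure on $N$ is a product measure in the entries, so ball volumes are comparable to a power of $R$. Finally, for $a$ in a compact set, $(aga^{-1})_{ij}$ is a combination, with bounded coefficients, of entries $g_{i'j'}$ with $i\le i'\le j'\le j$. This gives (L). ∎

## 4. Proof of Theorem B(1)

Since the action is non-tame, $G$ is noncompact. Being almost connected, it is then nondiscrete. Let $C$ be a cross section. By Theorem A and (F2), the orbit relation on $C$ is generated by an aperiodic Borel automorphism.

Partition $X$ in a Borel way into sets $W_c$ with $Uc\subset W_c\subset Vc$. Let $\widetilde X$ be the suspension flow over this automorphism, with roof function $c\mapsto\operatorname{vol}(W_c)$. The roof is bounded above and away from zero. By (F5), $X$ is LOE to $\widetilde X$.

The $\mathbb R$-flow $\widetilde X$ is free and non-tame. By [S1, Proposition 4.4], it has exactly $e(X)$ ergodic invariant probability measures. Now apply [S1, Theorem 9.1] to $\widetilde X$ and $\widetilde Y$. The same argument shows that $e(X)$ does not depend on $C$. ∎

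## 5. Towers of balls

In §§5–7 we assume $d\ge2$.

A *forest* is a standard Borel space $T$ with a Borel parent map $t\mapsto t^+$ that has no periodic points, such that each set ${\downarrow}t=\{s:s\le t\}$ is finite. Here $s\le t$ means that $t$ is obtained from $s$ by zero or more parent steps. Two nodes belong to the same *tree* if they have a common upper bound.

An *order embedding* is a Borel map $\iota$ between forests with $s\le t\iff\iota s\le\iota t$. Its image is cofinal in every tree it meets. Consequently, it sends different trees into different trees.

A *lamination* is a standard Borel space partitioned into *leaves*, each an oriented smooth $d$-manifold with a smooth positive volume form. An *isomorphism*, written $\cong$, is a Borel bijection that maps each leaf onto a leaf by an orientation- and volume-preserving diffeomorphism. A free Lie group action, with a right-invariant volume form, defines a lamination.

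A *tower over $T$* is a Borel family of orientation-preserving diffeomorphisms $u_t:\mathbb R^d\to O_t$ onto open subsets of leaves, with jointly Borel volume densities, such that:

- $O_t\subset O_{t^+}$;
- incomparable nodes have disjoint *cells* $O_t$;
- each leaf is the union of the cells of one tree.

Cells need not be relatively compact, and may have infinite volume. The tower is *strict* if each $O_t\setminus\bigcup_{s<t}O_s$ has positive volume. Restricting a tower along an order embedding gives a tower on a Borel union of leaves, and preserves strictness.

A *ball* is a smoothly embedded closed $d$-ball. A set $D$ is *$L$-bounded* if $D\subset Lx$ for all $x\in D$. A family is *$K$-separated* if the sets $KD$ are pairwise disjoint.

**Lemma 5.1.** *Let $G$ be a simply connected solvable Lie group of dimension $d$, and $K$ a compact identity neighborhood. There are a compact set $L$ and $2^d$ $K$-separated families of $L$-bounded balls in $G$ such that every $Kg$ lies in one of the balls.*

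*Proof.* We first prove this with open sets diffeomorphic to $\mathbb R^d$ in place of balls. The proof is by induction on the dimension, starting with the trivial group.

Choose a surjective homomorphism $\chi:G\to\mathbb R$ and a one-parameter subgroup $a$ with $\chi(a(s))=s$. The kernel of $\chi$ is simply connected and solvable. Choose $\zeta>6\max_K|\chi|$. Apply the induction hypothesis in the kernel to a compact neighborhood containing
$$\{a(-s-\chi(k))\,k\,a(s):k\in K,\ |s|\le\zeta\}.$$
For each resulting family $\mathcal U$ and each parity, take the sets
$$a\bigl((-2\zeta/3,2\zeta/3)\bigr)\,O\,a(j\zeta),\qquad O\in\mathcal U,$$
with $j\in\mathbb Z$ of that parity.

These sets are uniformly bounded. Different values of $j$ are $K$-separated by $\chi$, and different $O$ are $K$-separated by the induction hypothesis. Writing $g=a(s)na(j\zeta)$ with $|s|\le\zeta/2$ shows that $Kg$ lies in one of them.

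Now apply this version to $K^2$. For each open set $O$ obtained, the union of the sets $Kg$ with $K^2g\subset O$ has compact closure in $O$. Replace $O$ by a ball in $O$ containing this closure. ∎

**Proposition 5.2.** *Every free Borel action of a simply connected solvable Lie group has a strict tower.*

For $\mathbb R^d$, nested smooth balls were constructed in [S4]. We use the same idea of pushing boundaries off earlier balls, and the recurrence argument of [BJ].

*Proof.* First we transfer Lemma 5.1 to $X$. Given $K$, take its bound $L$ and families $\mathcal U_j$. Apply Proposition 3.1 to $VKL$. For each pair $(i,j)$, take the balls $Dc$ such that $c\in C$, $D\in\mathcal U_j$, and
$$\varphi_i\equiv c\quad\text{on }C\cap VKDc.$$
This is a Borel family of $L$-bounded balls. It is $K$-separated: if $y\in KDc\cap KD'c'$, then any point of $C\cap Vy$ shows that $c=c'$, and hence $D=D'$.

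Given $x$, some $\varphi_i$ has a constant value $c$ on $VKLx$. Write $x=gc$, and choose $D\supset Kg$ in some $\mathcal U_j$. Then $Kx\subset Dc\subset Lx$, so $Dc$ belongs to family $(i,j)$. The number of families is independent of $K$.

Put $P_1=F_1$. Given $P_n$, apply this construction to $K=P_nF_n$, obtaining $L_n$-bounded families $\mathcal B_{n,i}$. Choose a compact symmetric $P_{n+1}$ whose interior contains $P_nL_nP_n$.

For each $x$ there is an $i$ with the following property: for every compact $F$, there are infinitely many $n$ such that $P_nFx$ lies in a ball of $\mathcal B_{n,i}$. This property is invariant and Borel. On each orbit use the least such $i$, and call the resulting families $\mathcal B_n$.

By induction on $n$, replace each $D\in\mathcal B_n$ by a ball $D'$ such that:

1. $D'\subset(\operatorname{int}P_n)D$;
2. $\operatorname{int}D'$ contains $\{y:P_ny\subset D\}$;
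3. $\partial D'$ misses all balls constructed at earlier stages.

To see that $D'$ exists, note that the maximal earlier balls are disjoint and locally finite. For each one, say $A$, that meets $\partial D$, take a slightly larger open ball $A^*$. Choose these to be $(\operatorname{int}P_n)$-bounded, disjoint from one another, and disjoint from the other maximal earlier balls. There is a diffeomorphism $f$, supported in their union, that shrinks each such $A$ into the complement of $\partial D$. Then $D'=f^{-1}(D)$ satisfies all three conditions.

The conditions are open in the embedding defining $D'$. So we may choose $D'$ from a fixed countable dense set of embeddings, in the coordinates based at the point $c$ attached to $D$. This makes the construction Borel.

Balls from the same stage are disjoint. Any two balls are therefore disjoint, or one lies in the interior of the other. Each ball contains finitely many others, and each compact subset of an orbit lies in the interior of some ball. Their interiors form a strict tower. ∎

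## 6. Moving volume in a tower

The first lemma is a relative Borel form of the theorem of Greene and Shiohama [GS].

**Lemma 6.1.** *Let $\omega,\omega'$ be positive smooth volume forms on $\mathbb R^d$ with equal total volume, possibly infinite. Let $(e_i)$ and $(e_i')$ be finite lists of embeddings as in (F6), with $e_i^*\omega=e_i'^*\omega'$. There is an orientation-preserving diffeomorphism $g$ with $ge_i=e_i'$ and $g^*\omega'=\omega$. It can be chosen as a Borel function of the data.*

*Proof.* By the disc theorem, assume $e_i=e_i'$. The forms then agree on the union $A$ of the images.

Choose two exhaustions by concentric round balls with $A$ in their interiors, so that the $j$th ball of the first has $\omega$-volume equal to the $\omega'$-volume of the $j$th ball of the second. After a radial diffeomorphism fixing $A$, the exhaustions coincide. Let $\Sigma$ be the union of $\partial A$ and their boundary spheres.

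In a collar of a component of $\Sigma$, write the forms as $f\,dr\wedge d\theta$ and $f'\,dr\wedge d\theta$. Near $r=0$, define $\rho(r,\theta)$ by
$$\int_0^\rho f'(s,\theta)\,ds=\int_0^r f(s,\theta)\,ds.$$
The map $(r,\theta)\mapsto(\rho,\theta)$ pulls $\omega'$ back to $\omega$ and fixes the points of $A\cup\Sigma$.

Replace $\rho$ by $r+\chi(r)(\rho-r)$, where $\chi$ is a cutoff equal to $1$ near $0$, with small support and with $|r\chi'(r)|$ small. Since $\rho-r=O(r)$, the $r$-derivative remains positive. We may thus assume that the forms agree near $A\cup\Sigma$.

On each component of $\mathbb R^d\setminus(A\cup\Sigma)$, their difference now has compact support and integral zero. Here we use $d\ge2$: the annuli are connected, as is the complement of $A$ in the first ball. Apply Moser's theorem on each component.

Finally, the Polish group $\mathrm{Diff}^+(\mathbb R^d)$ acts continuously on the Polish space of tuples $(\omega,e_1,\dots,e_n)$. We have just described its orbit relation by Borel conditions. Apply (F4). ∎

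**Lemma 6.2.** *If two laminations have towers over the same forest, and corresponding cells have equal volumes, then they are isomorphic.*

*Proof.* Denote the towers by $u_t:\mathbb R^d\to O_t$ and $u_t':\mathbb R^d\to O_t'$. Let $\overline B_n$ be the closed round ball of radius $n$.

By recursion on $n=|{\downarrow}t|$, we choose an orientation- and volume-preserving diffeomorphism $f_t:O_t\to O_t'$ and a ball $D_t\subset O_t$. Use Lemma 6.1 to make $f_t$ agree with $f_s$ on $D_s$ for every child $s$ of $t$. Then let $D_t=u_t(\overline B_q)$, where $q$ is the least integer for which $\operatorname{int}D_t$ contains all these $D_s$, as well as
$$u_s(\overline B_n)\ \text{ and }\ f_t^{-1}u_s'(\overline B_n)\qquad\text{for all }s\le t.$$
The maps $f_t|D_t$ are compatible. The interiors of their domains and ranges exhaust the corresponding leaves. Their union is the required Borel isomorphism. ∎

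### Model laminations

Let $m:T\to(0,\infty]$ be Borel. Order each tree linearly by listing, recursively, the subtrees of the children of $t$ in a fixed Borel order, followed by $t$. Each ${\downarrow}t$ is then an interval. Assign a closed unit interval $J_s$ to each node, and lay these end to end in this order.

For a function $f$ from an interval of nodes to $(0,\infty]$, define the histogram
$$Z(f)=\operatorname{int}\Bigl(\bigcup_s J_s\times[0,f(s))\Bigr)\times(0,1)^{d-2}.$$
Let $Z(T,m)$ be the lamination whose leaves are the histograms of $m$ on the trees of $T$, with Lebesgue volume. It is a standard Borel space: a point is specified by a node and its coordinates in the half-open column over that node.

Suppose that $f_t:{\downarrow}t\to(0,\infty]$ depends on $t$ in a Borel way. Suppose also that $f_t(s)$ is nondecreasing in $t$, with limit $m(s)$ along the ancestors of $s$. Then the sets $Z(f_t)$ form a tower, with volumes $\sum_{s\le t}f_t(s)$.

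Only the Borel parametrization needs comment. The planar factor $W$ of $Z(f_t)$ lies over an open interval $I$. Its vertical sections are intervals containing a common height $y_0$. Sum fixed bump functions over the rational discs with closure in $W$, using fixed rapidly decreasing coefficients. This gives a bounded, Lipschitz, smooth function $\psi\ge0$ that is positive exactly on $W$. Then
$$(\xi,y)\longmapsto\Bigl(\xi,\int_{y_0}^y\frac{dv}{\psi(\xi,v)}\Bigr)$$
is a diffeomorphism $W\to I\times\mathbb R$, and depends on $t$ in a Borel way.

The choice $f_t=m|{\downarrow}t$ gives the *standard tower* of $Z(T,m)$.

Suppose the leaves of $X$ correspond to the trees of a forest. An *allocation* is a Borel map $a$ from $X$ to the forest that respects this correspondence and satisfies
$$m_a(t):=\operatorname{vol}(a^{-1}(t))>0\qquad\text{for every }t.$$
No continuity or boundedness is required. The next lemma converts such a measurable redistribution of volume into a diffeomorphism.

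**Lemma 6.3.** *Suppose $X$ has a strict tower over $T$, and $T$ is order-embedded in a forest $T^*$, meeting every tree. Then $X\cong Z(T^*,m_a)$ for every allocation $a:X\to T^*$.*

*Proof.* Call a Borel function $w\ge0$ on pairs of nodes in the same tree of $T$ a *plan* from $m$ to $m'$ if its row sums are $m$ and its column sums are $m'$. Infinite values are allowed. We first show that a plan between positive functions gives $Z(T,m)\cong Z(T,m')$.

Suppose first that $w$ is supported on pairs $s\le s'$ and is positive on the diagonal. The functions
$$f_t(s)=\sum_{s\le s'\le t}w(s,s')$$
give a tower on $Z(T,m)$ with volumes $\sum_{s'\le t}m'(s')$. Lemma 6.2 applies.

Next suppose only that $w$ is positive on the diagonal. Send the mass $w(s,s')$ to the least upper bound of $s$ and $s'$. This gives plans of the first kind from both $m$ and $m'$ to a common function.

In general, average $w$ with the diagonal plan of $m$, and separately with that of $m'$. These averages are positive on the diagonal, and connect both $m$ and $m'$ to $(m+m')/2$. This proves the claim.

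Now let $a_0(x)$ be the least node of $T$ whose cell contains $x$. It is an allocation by strictness, and $X\cong Z(T,m_{a_0})$ by Lemma 6.2.

Let $a_1(x)$ be the least node of $T$ that is $\ge a(x)$. Restricting the standard tower of $Z(T^*,m_a)$ to $T$ gives $Z(T^*,m_a)\cong Z(T,m_{a_1})$, again by Lemma 6.2. Finally,
$$w(s,s')=\operatorname{vol}\bigl(a_0^{-1}(s)\cap a_1^{-1}(s')\bigr)$$
is a plan from $m_{a_0}$ to $m_{a_1}$. ∎

## 7. Proof of Theorem B(2)

It remains to compare different forests. Where there are invariant measures, we interleave the forests, following the back-and-forth arguments of [Fe, S3]. Elsewhere we use a Schröder–Bernstein argument, in the spirit of [MR].

Call a forest non-tame if the relation of belonging to the same tree is non-tame.

**Lemma 7.1.** *Every forest order-embeds into every non-tame forest. Consequently, $Z(T,\infty)\cong Z(T',\infty)$ for all non-tame forests $T,T'$.*

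*Proof.* Let $T_{\mathrm{dy}}$ consist of the pairs $(n,z)$ with $z\in2^{[n,\infty)}$. Its parent map deletes the first bit.

*Embedding $T$ in $T_{\mathrm{dy}}$.* Assume $T\subset2^{\mathbb N}$. For $t\in T$, list ${\downarrow}t^+$ lexicographically. Record the first $|{\downarrow}t^+|$ bits of each entry, which entries belong to ${\downarrow}t$, and which entry is $t$. Encode this finite record by a positive integer $\kappa(t)$.

The sequence $\kappa(t),\kappa(t^+),\dots$ determines $t$: it lets us track $t$ through the successive lists and read arbitrarily many of its bits.

By recursion, choose Borel integers $l(t)\ge0$ with $l(t^+)>l(t)+\kappa(t)$. Define $z_t\in2^{[l(t),\infty)}$ by filling each interval $[l(s),l(s^+))$, for $s\ge t$, with zeros followed by $\kappa(s)$ ones.

The map $t\mapsto(l(t),z_t)$ preserves order. Conversely, suppose $z_{t'}$ is a restriction of $z_t$. The lengths of the runs of ones show that the code sequence of $t'$ is a tail of that of $t$. Hence $t\le t'$.

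*Embedding $T_{\mathrm{dy}}$ in a non-tame $T'$.* By (F3), take a Borel embedding $f:2^{\mathbb N}\to T'$ of $E_0$ into the tree relation. Let $\tau_q(y)$ be the least upper bound of the nodes $f(y')$ for which $y'$ agrees with $y$ on $[q,\infty)$.

Let $N_q(y)$ be the least $N$ such that every $y'$ with $f(y')\le\tau_q(y)$ agrees with $y$ on $[N,\infty)$. It is finite because ${\downarrow}\tau_q(y)$ is finite. The Borel functions $N_q$ are all continuous on an intersection $\bigcap_n W_n$ of dense open sets.

Put $q_{-1}=-1$. We choose free positions $q_0<q_1<\cdots$, and fix the bits at all other positions. At stage $n$ there are finitely many possible words of length $q_{n-1}+1$. Extend them by a common word so that each resulting cylinder lies in $W_n$, and $N_{q_{n-1}+1}$ is constant on its intersection with $\bigcap_jW_j$. Pad with zeros until the length exceeds these constants. The next position is $q_n$.

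For $\tilde z\in2^{\mathbb N}$, let $y(\tilde z)$ be the sequence obtained by inserting $\tilde z$ in the free positions. Define
$$\iota(n,z)=\tau_{q_{n-1}+1}\bigl(y(\tilde z)\bigr),$$
where $\tilde z$ is any extension of $z$. This is well defined and preserves order.

Suppose $\iota(n,z)\le\iota(n',z')$. Every extension $\tilde z$ of $z$ satisfies $f(y(\tilde z))\le\iota(n',z')$. By the choice of $q_{n'}$, it therefore extends $z'$. This forces $(n,z)\le(n',z')$.

For the last assertion, Lemma 6.2 now identifies each of $Z(T,\infty)$ and $Z(T',\infty)$ with a Borel union of leaves of the other. The Schröder–Bernstein bijection is Borel, and on each leaf it equals one embedding or the inverse of the other. ∎

Now let $X,Y$ be as in Theorem B(2). By part (1), fix an LOE $\phi:X\to Y$. By Proposition 5.2, fix strict towers over forests $T$ and $T'$. Use $\phi$ to identify the trees of both forests with the orbits of $X$. Let $C$ be a cross section of $X$.

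**Lemma 7.2.** *There is an invariant Borel set $C^*\subset C$ whose complement has no invariant probability measure, with the following property. Over the orbits meeting $C^*$, cofinal subforests of $T$ and $T'$ order-embed in a single forest $T^*$, meeting every tree and respecting the correspondence of orbits.*

*Proof.* If $C$ has no invariant probability measure, take $C^*=\varnothing$. Otherwise, let $c\mapsto\mu_c$ be as in (F3).

Choose Borel maps $\gamma:C\to T$ and $\gamma':C\to T'$ respecting orbits. We may make them finite-to-one: partition the domain into countably many sets of injectivity, and on the $j$th set replace each value by its $j$th ancestor.

Let $\gamma_n(c)$ be the largest $t\ge\gamma(c)$ with $|{\downarrow}t|\le n$, when one exists. Define $\gamma_n'$ similarly. These partial maps have finite fibers. On any finite subset of an orbit, they are defined and constant for all large $n$.

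We choose integers $n_1<n_2<\cdots$ as Borel functions of $\mu_c$, starting with $n_1=1$. Write $\beta_j=\gamma_{n_j}$ for odd $j$, and $\beta_j=\gamma_{n_j}'$ for even $j$. Let $[c]_j$ be the $\beta_j$-fiber of $c$, or $\{c\}$ if $\beta_j(c)$ is undefined. Take the least $n_{j+1}>n_j$ for which the following holds on a set of measure greater than $1-2^{-j}$:

$(*_j)$ The map $\beta_{j+1}$ is defined and constant on $[c]_j$, and $|{\downarrow}\beta_{j+1}(c)|>n_j$.

Let $C_k$ be the set of $c$ such that $\beta_k(c)$ is defined and $(*_j)$ holds for all $j\ge k$. These sets increase, and $C_k$ is a union of $\beta_k$-fibers. Their union $C^*$ is invariant, since equivalent points eventually have the same fibers. By Borel–Cantelli, $C^*$ is conull for every ergodic invariant probability measure. Its complement therefore has no invariant probability measure.

Put
$$T^*=\{(k,\beta_k(c)):c\in C_k\},\qquad (k,\beta_k(c))^+=(k+1,\beta_{k+1}(c)).$$
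The parent map is well defined by $(*_k)$. Since the fibers are finite, this is a forest, with one tree for each class in $C^*$.

Its odd levels order-embed in $T$ by forgetting $k$. Preservation of order is clear. Conversely, suppose $\beta_k(c)\le\beta_{k'}(c')$, with $k,k'$ odd, $c\in C_k$ and $c'\in C_{k'}$. Then $\beta_{k'}(c)=\beta_{k'}(c')$, so $c\in C_{k'}$. If $k>k'$, condition $(*_{k-1})$ gives $|{\downarrow}\beta_k(c)|>n_{k'}$, a contradiction. So $k\le k'$, as required.

Likewise, the even levels order-embed in $T'$. ∎

*Completion of the proof.* By (F3), we may shrink $C^*$ so that its complement is non-tame and still has no invariant probability measure. Let $X_1$ be the union of the orbits meeting $C^*$, let $X_0=X\setminus X_1$, and put $Y_i=\phi(X_i)$.

Choose a Borel injection $T^*\to C^*\times\mathbb N$ respecting orbits, and partition $U$ into Borel sets $U_i$ of positive measure. Send $U_ic$ to the node coded by $(c,i)$, when there is one. Extend this to the rest of $X_1$ by any Borel map respecting orbits. The result is an allocation $a:X_1\to T^*$.

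Since $\phi$ is an LOE, $a\circ\phi^{-1}$ is an allocation on $Y_1$ with the same masses. Applying Lemma 6.3 to the odd and even levels gives
$$X_1\cong Z(T^*,m_a)\cong Y_1.$$

Let $S$ be the part of either $T$ or $T'$ lying over $X_0$. By (F3), there is a Borel injection $S\times\mathbb N\to C\cap X_0$ respecting orbits. Send $Uc$ to $t$ whenever $c$ is the image of some $(t,i)$, and extend as before. All masses of this allocation are infinite. For the part of $T'$, transfer it to $Y_0$ by $\phi$.

By Lemma 6.3, both $X_0$ and $Y_0$ are isomorphic to models $Z(S,\infty)$ with $S$ non-tame. Lemma 7.1 gives $X_0\cong Y_0$. Hence $X\cong Y$. ∎

## 8. Proof of Theorem C

Let $\Omega$ be a half-open box that tiles $\mathbb R^d$ under a lattice $\Lambda$. Suppose $\Omega=\bigsqcup_iT_i$ is a finite partition into boxes. Call $\gamma\in\mathbb R^d/\Lambda$ an *exchange* if there are representatives $v_i$ of $\gamma$ with
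$$\Omega=\bigsqcup_i(T_i+v_i).$$

**Proposition 8.1.** *If finitely many exchanges generate a dense subgroup of $\mathbb R^d/\Lambda$, then the conclusion of Theorem C holds for $(T_i)$.*

This implies Theorem C, as follows.

For (1), take $\Omega=[0,1+\alpha)^d$ and $\Lambda=(1+\alpha)\mathbb Z^d$, and cut each side at $1$. Swapping the two intervals in coordinate $i$ is the exchange $\alpha e_i$. These exchanges generate a dense subgroup because $\alpha/(1+\alpha)$ is irrational.

For (2), the boxes partition $\Omega=[0,1)^d$; they are suggested by the notched cubes of [KQS]. Central reflection of the cube rearranges them, up to boundaries, by the translations
$$v_0=(1-\alpha)\sum_je_j,\qquad v_i=-\alpha e_i+(1-\alpha)\sum_{j>i}e_j.$$
The differences $b_i=v_{i-1}-v_i$ are $b_1=e_1$ and $b_i=e_i-\alpha e_{i-1}$. This basis is unitriangular, so $\Omega$ tiles under the lattice $\Lambda$ it generates. The exchange
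$$v_d=-(\alpha b_d+\alpha^2b_{d-1}+\dots+\alpha^db_1)$$
generates a dense subgroup by Kronecker's theorem.

*Proof of Proposition 8.1.* We combine Rudolph's summable corrections with a nested family of regions built as in [BJ, MU]. Each correction is spread over many nested boundaries, with one exchange at each boundary.

Use the sup metric, and write $Q(c,R)$ for the closed cube of radius $R$ about $c$. Put $w=2\operatorname{diam}\Omega$. Let $\Sigma$ consist of $0$ and the given exchanges. A closed subsemigroup of a compact group is a group. So there are integers $J_n\ge1$ such that sums of $J_n$ elements of $\Sigma$ are $2^{-n}$-dense in $\mathbb R^d/\Lambda$.

**Step 1: nested regions.** Choose $R_n$ recursively so that
$$R_n>\max\bigl(2w,J_n(\delta_n+w)\bigr),\qquad\text{where }\delta_n=8\sum_{m<n}R_m.$$

There are Borel sets $D_n$ such that the cubes $Q(c,4R_n)$, $c\in D_n$, are disjoint for each $n$, and every compact subset of an orbit lies in some $Q(c,R_n)$, $c\in D_n$, for infinitely many $n$. To construct them, take an $R_n/2$-separated, $R_n/2$-dense cross section. By (F1), split it into a number of color classes independent of $n$, each having distances greater than $8R_n$. On each orbit some color index has the required recurrence property. Use the least one.

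For a set $A$ in an orbit, let $S_m(A)$ be the union of $A$ and all cubes $Q(c,4R_m)$, $c\in D_m$, that meet $A$. Define the *regions of level $n$* by
$$A_{n,c,j}=S_1S_2\cdots S_{n-1}\bigl(Q(c,R_n+j(\delta_n+w))\bigr),\qquad c\in D_n,\quad 0\le j<J_n.$$
The operators enlarge the initial cube by at most $\delta_n$. Thus $A_{n,c,j}\subset Q(c,2R_n)$, and for $j<J_n-1$ its $w$-neighborhood lies in $A_{n,c,j+1}$.

Let $m<n$ and $c'\in D_m$. After $S_m$ is applied, the cube $Q(c',4R_m)$ is either contained in the current set or disjoint from it. The remaining enlargement is at most $\delta_m<R_m$. So a region of level $n$ either contains $Q(c',4R_m)$ or misses $Q(c',3R_m)$.

Consequently, two distinct regions are more than $2w$ apart, or one contains the $w$-neighborhood of the other. The regions form a forest and exhaust every orbit. Call $A_{n,c,0}$ a *core*, with *center* $c$. Its *chain* $(A_{n,c,j})_j$ consists of consecutive nodes of the forest.

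**Step 2: phases.** We assign to each region $A$ an exchange $\sigma(A)\in\Sigma$, and a coset $z(A)$ of $\Lambda$ in its orbit, so that
$$z(A)=z(A^+)+\sigma(A).\tag{5}$$

For a core $K$, let $K^*$ be the least core strictly above it. The path from $K$ up to, but excluding, $K^*$ consists of the chain of $K$, followed by final segments of chains of higher level. The cores of those chains also have $K^*$ as their next core.

For each $K^*$, process the finitely many corresponding cores $K$ in decreasing order of level. When $K$ is reached, the exchanges on its path are already fixed, except for those on its own chain. If $K$ has level $n$, choose these $J_n$ exchanges so that
$$\Bigl\|c(K^*)-c(K)+\sum_{K\le B<K^*}\sigma(B)\Bigr\|_{\mathbb R^d/\Lambda}\le2^{-n},\tag{6}$$
where $c(\cdot)$ denotes the center. This defines $\sigma$ everywhere in a Borel way.

Let $K_1<K_2<\cdots$ be the cores above $A$. Their levels increase strictly. By (6), the cosets
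$$c(K_i)+\Lambda+\sum_{A\le B<K_i}\sigma(B)$$
converge. Their limit $z(A)$ is Borel and satisfies (5).

**Step 3: tilings.** A coset $z$ determines a periodic tiling $\mathcal P_z$, with tiles $y+T_i$ for $y\in z$. Its tiles are grouped into *blocks* $y+\Omega$. Rearranging a block by an exchange $\gamma$ fills the same set with tiles of $\mathcal P_{z+\gamma}$, one of each type.

By recursion, we construct for each region $A$ a tiling $\mathcal T_A$ of its orbit, divided into *groups* that contain one tile of each type. It will differ from $\mathcal P_{z(A)}$, grouped by blocks, only on finitely many blocks contained in $A$.

Start with $\mathcal P_{z(A)}$. For each child $B$ of $A$, rearrange by $\sigma(B)$ all blocks meeting the $(w/2)$-neighborhood of $B$. These blocks lie in $A$, and different children use different blocks.

By (5), the resulting finite patch consists of tiles of $\mathcal P_{z(B)}$. It has equally many tiles of each type, and contains every block of $\mathcal P_{z(B)}$ that meets $B$. On those blocks, substitute the tiles and groups of $\mathcal T_B$. The rest of the patch still has equally many tiles of each type, so we can group them lexicographically. This defines $\mathcal T_A$.

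Every group of $\mathcal T_B$ that meets $B$ is a group of $\mathcal T_A$. Since the regions exhaust each orbit, the groups stabilize to a Borel tiling of all of $X$. The groups give the required bijections between tile types. ∎

## References

- [BJ] C. Boykin, S. Jackson, *Borel boundedness and the lattice rounding property*, Contemp. Math. 425 (2007).
- [BK] H. Becker, A. Kechris, *The Descriptive Set Theory of Polish Group Actions*, Cambridge, 1996.
- [Br] E. Breuillard, *Geometry of locally compact groups of polynomial growth and shape of large balls*, Groups Geom. Dyn. 8 (2014).
- [BY] A. Bernshteyn, J. Yu, *Large-scale geometry of Borel graphs of polynomial growth*, Adv. Math. 473 (2025).
- [CJMST] C. Conley, S. Jackson, A. Marks, B. Seward, R. Tucker-Drob, *Borel asymptotic dimension and hyperfinite equivalence relations*, Duke Math. J. 172 (2023).
- [Co] M. Cotton, *Abelian group actions and hypersmooth equivalence relations*, Ann. Pure Appl. Logic 173 (2022).
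- [DJK] R. Dougherty, S. Jackson, A. Kechris, *The structure of hyperfinite Borel equivalence relations*, Trans. AMS 341 (1994).
- [Fe] J. Feldman, *Changing orbit equivalences of $\mathbb R^d$ actions, $d\ge2$, to be $C^\infty$ on orbits*, Internat. J. Math. 2 (1991).
- [GJ] S. Gao, S. Jackson, *Countable abelian group actions and hyperfinite equivalence relations*, Invent. Math. 201 (2015).
- [GMRS] J. Grebík, A. Marks, V. Rozhoň, F. Shinko, *Borel dimension growth and hyperfiniteness*, arXiv:2608.22565.
- [GS] R. Greene, K. Shiohama, *Diffeomorphisms and volume-preserving embeddings of noncompact manifolds*, Trans. AMS 255 (1979).
- [Gu] Y. Guivarc'h, *Croissance polynomiale et périodes des fonctions harmoniques*, Bull. Soc. Math. France 101 (1973).
- [JKL] S. Jackson, A. Kechris, A. Louveau, *Countable Borel equivalence relations*, J. Math. Log. 2 (2002).
- [KQS] B. Kra, A. Quas, A. Şahin, *Rudolph's two step coding theorem and Alpern's lemma for $\mathbb R^d$ actions*, arXiv:1210.5228.
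- [KST] A. Kechris, S. Solecki, S. Todorcevic, *Borel chromatic numbers*, Adv. Math. 141 (1999).
- [Ma] R. D. Mauldin, *Borel parametrizations*, Trans. AMS 250 (1979).
- [Mo] J. Moser, *On the volume elements on a manifold*, Trans. AMS 120 (1965).
- [MR] B. Miller, C. Rosendal, *Descriptive Kakutani equivalence*, J. Eur. Math. Soc. 12 (2010).
- [MU] A. Marks, S. Unger, *Borel circle squaring*, Ann. of Math. 186 (2017).
- [Pa] R. Palais, *Extending diffeomorphisms*, Proc. AMS 11 (1960).
- [R1] D. Rudolph, *Smooth orbit equivalence of ergodic $\mathbb R^d$ actions, $d\ge2$*, Trans. AMS 253 (1979).
- [R2] D. Rudolph, *Rectangular tilings of $\mathbb R^n$ and free $\mathbb R^n$-actions*, Lecture Notes in Math. 1342 (1988).
- [S1] K. Slutsky, *Lebesgue orbit equivalence of multidimensional Borel flows*, arXiv:1504.00958.
- [S2] K. Slutsky, *Regular cross sections of Borel flows*, arXiv:1507.02252.
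- [S3] K. Slutsky, *On time change equivalence of Borel flows*, arXiv:1609.05588.
- [S4] K. Slutsky, *Smooth orbit equivalence of multidimensional Borel flows*, Adv. Math. 381 (2021).
- [SS] S. Schneider, B. Seward, *Locally nilpotent groups and hyperfinite equivalence relations*, Math. Res. Lett. 31 (2024).
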